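\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\begin{document}
\title[Mixed moments of Dirichlet $L$-functions]{On mixed moments of Dirichlet $L$-functions of arbitrarily high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $a\geq3$ we evaluate the mean of $L(\frac12+it,\chi)^aL(\frac12-it,\overline\chi)^3$ over primitive characters of conductor about $Q$, with a fixed weight in $t$. The result is unconditional, saves a power of $Q$, and confirms every term predicted by Conrey, Farmer, Keating, Rubinstein and Snaith. When $a=3$ no average over $t$ is needed, and we obtain the twisted sixth moment at the central point. This proves the splitting conjecture of Bui and Keating for the sixth moment, on average over the modulus.
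\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the mean values of
\begin{equation*}
L(\tfrac12+it,\chi)^a\,L(\tfrac12-it,\overline\chi)^b
\end{equation*}
as $\chi$ runs over primitive Dirichlet characters of large conductor $q$. We call $a+b$ the order of the moment. The choice $a=b=k$ gives the usual $2k$-th power moment.

For a single modulus the $2k$-th moment has been evaluated when $k=1$ \cite{P} and when $k=2$ \cite{HB,So,Y1}. More is known if one also averages over $q\asymp Q$. Huxley \cite{Hu} bounded the sixth and eighth moments sharply. Conrey, Iwaniec and Soundararajan \cite{CIS} found an asymptotic formula for the sixth moment with a short integral over $t$, and Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR6} removed this integral. The leading term of the eighth moment is known with an integral over $t$ \cite{CL,CLMR8}. Order eight is the limit of the large sieve, and no higher absolute moment is known to be $O(Q^\varepsilon)$. For general $k$, Baluyot and Turnage-Butterbaugh \cite{BT} found the first off-diagonal terms in a Dirichlet polynomial approximation to the moment, assuming the generalized Lindel\"of hypothesis.

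To state what is expected, let $\chi(-1)=(-1)^{\fa}$ with $\fa\in\{0,1\}$, and write the functional equation as
\begin{equation*}
L(\tfrac12+s,\chi)=\epsilon_\chi\mathcal X_\chi(s)L(\tfrac12-s,\overline\chi),\qquad
\mathcal X_\chi(s)=\Big(\frac q\pi\Big)^{-s}\frac{\Gamma(\frac{1/2-s+\fa}2)}{\Gamma(\frac{1/2+s+\fa}2)},
\end{equation*}
where $\epsilon_\chi=\tau(\chi)/(i^{\fa}\sqrt q)$. Let $A$ and $B$ be finite multisets of complex numbers, and let $h,h'$ be positive integers, which we suppress in the notation. Define $\tau_A$ by $\prod_{\alpha\in A}\zeta(s+\alpha)=\sum\tau_A(n)n^{-s}$, and put
\begin{align*}
\mathcal L_\chi(A,B)&=\chi(h)\overline\chi(h')\prod_{\alpha\in A}L(\tfrac12+\alpha,\chi)\prod_{\beta\in B}L(\tfrac12+\beta,\overline\chi),\\
\mathcal D_q(A,B)&=\sum_{\substack{hn=h'n'\\(hn,q)=1}}\frac{\tau_A(n)\tau_B(n')}{\sqrt{nn'}},\\
\mathcal M_\chi(A,B)&=\sum_{\substack{U\subset A,\ V\subset B\\|U|=|V|}}\mathcal D_q\big((A\setminus U)\cup(-V),(B\setminus V)\cup(-U)\big)\prod_{u\in U\cup V}\mathcal X_\chi(u),
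\end{align*}
the series being continued meromorphically. The terms with $|U|=j$ are called the $j$-swap terms. The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, which refines the random matrix conjecture of Keating and Snaith \cite{KS}, makes the following prediction.

\begin{conj}
Fix $|A|$, $|B|$, $h$ and $h'$, and let the elements of $A$ and $B$ be $O(1/\log q)$. Then the mean of $\mathcal L_\chi(A,B)-\mathcal M_\chi(A,B)$ over the primitive characters modulo $q$ is $O(q^{-\delta})$ for some $\delta>0$.
\end{conj}

We prove an averaged form of this for $|B|=3$ and arbitrarily large $|A|$. Fix a smooth function $\Psi\geq0$, supported in $[1,2]$ and not identically zero. With $\sum^*$ denoting a sum over primitive characters, set
\begin{equation*}
\langle F\rangle=\frac1{C_Q}\sum_q\Psi\Big(\frac qQ\Big)\frac1{\varphi(q)}\sums_{\chi\,(\mathrm{mod}\,q)}F(\chi),
\end{equation*}
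where $C_Q\asymp Q$ is chosen so that $\langle1\rangle=1$. Fix also a function $\omega(t)$ which is holomorphic in $|\im t|<\frac12$ and decays there faster than any power of $|t|$, for instance $e^{-t^2}$.

\begin{theo}
For every integer $a\geq3$ there is a $\delta>0$ with the following property. Let $|A|=a$ and $|B|=3$, let the elements of $A$ and $B$ be $O(1/\log Q)$, and let $h,h'\leq Q^\delta$. Then
\begin{equation*}
\int_{-\infty}^\infty\omega(t)\big\langle\mathcal L_\chi(A+it,B-it)-\mathcal M_\chi(A+it,B-it)\big\rangle\,dt\ll Q^{-\delta}.
\end{equation*}
\end{theo}

Sections 2--4 are devoted to this theorem. In Section 5 we extract the leading term, which is the product of an arithmetic factor and a random matrix factor. Write
\begin{equation*}
E_p(a)=\sum_{j\geq0}\frac{d_a(p^j)d_3(p^j)}{p^j},\qquad E(a)=\prod_p\Big(1-\frac1p\Big)^{3a}E_p(a).
\end{equation*}

\begin{theo}
Let $a\geq3$ be an integer and suppose that $\int\omega(t)dt=1$. Then, as $Q\rightarrow\infty$,
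\begin{multline*}
\int_{-\infty}^\infty\omega(t)\big\langle L(\tfrac12+it,\chi)^aL(\tfrac12-it,\overline\chi)^3\big\rangle\,dt\\
\sim E(a)\frac{G(a+1)G(4)}{G(a+4)}\Big\langle\prod_{p|q}E_p(a)^{-1}\Big\rangle(\log Q)^{3a},
\end{multline*}
where $G$ is the Barnes function.
\end{theo}

\textbf{Remark 1}.\quad These moments have unbounded order, and they contain two-swap and three-swap terms. When $a=2k-3$ the integrand is $|L(\frac12+it,\chi)|^{2k}$ multiplied by the $(k-3)$-th power of the root number $\epsilon_\chi\mathcal X_\chi(it)$. As far as we know, the only case of Theorem 1 in the literature is $a=3$, $h=h'=1$.\\

\textbf{Remark 2}.\quad We obtain no absolute moment beyond the sixth, and nothing for an individual modulus. For $a>3$ the integral over $t$ is essential to our proof.\\

For $a=3$ that integral can be dispensed with, as we show in Section 6. The untwisted case of the next theorem is the result of \cite{CLMR6}, with a different normalization.

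\begin{theo}
There is a $\delta>0$ such that, if $|A|=|B|=3$, the elements of $A$ and $B$ are $O(1/\log Q)$, and $h,h'\leq Q^\delta$, then
\begin{equation*}
\langle\mathcal L_\chi(A,B)\rangle=\langle\mathcal M_\chi(A,B)\rangle+O(Q^{-\delta}).
\end{equation*}
\end{theo}

The twist lets us test the explanation, proposed by Gonek, Hughes and Keating \cite{GHK}, of why the two factors in Theorem 2 separate. Bui and Keating \cite[Theorem 1]{BK} showed that
\begin{equation}\label{hybrid}
L(\tfrac12,\chi)=P_X(\chi)Z_X(\chi)\big(1+O((\log X)^{-2})\big),\quad P_X(\chi)=\exp\bigg(\sum_{n\leq X}\frac{\Lambda(n)\chi(n)}{\sqrt n\log n}\bigg),
\end{equation}
where $Z_X(\chi)$ is a smoothed product over the zeros within about $1/\log X$ of the central point. They expected the primes and the zeros to contribute independently.

\begin{conj}
Let $k\geq0$, and let $X,q\rightarrow\infty$ with $X\ll(\log q)^{2-\varepsilon}$. Over the primitive characters modulo $q$, the mean of $|L(\frac12,\chi)|^{2k}$ is asymptotic to the product of the means of $|P_X(\chi)|^{2k}$ and $|Z_X(\chi)|^{2k}$. If $q$ has at most $X^{1+o(1)}$ prime factors, the last mean is asymptotic to
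\begin{equation*}
\frac{G^2(k+1)}{G(2k+1)}\Big(\frac{\log q}{e^\gamma\log X}\Big)^{k^2}.
\end{equation*}
\end{conj}

They proved this for $k=1$, and for $k=2$ when $X\ll(\log\log q)^{2-\varepsilon}$. For the zeta function, Heap \cite{He} has proved the analogous statement up to constant factors on the Riemann hypothesis. Section 7 settles the case $k=3$ on average over $q$.

\begin{theo}
Fix $0<\varepsilon_0<1$, and let $X,Q\rightarrow\infty$ with $X\ll(\log Q)^{2-\varepsilon_0}$. Then
\begin{equation*}
\langle|Z_X(\chi)|^6\rangle\sim\frac{42}{9!}\Big(\frac{\log Q}{e^\gamma\log X}\Big)^9\quad\text{and}\quad
\langle|L(\tfrac12,\chi)|^6\rangle\sim\langle|P_X(\chi)|^6\rangle\,\langle|Z_X(\chi)|^6\rangle.
\end{equation*}
\end{theo}

We now describe the proof of Theorem 1. After the functional equation is applied to the three conjugate factors, one is averaging $\overline{\epsilon_\chi}^{\,3}$ against a product of $a+3$ character sums, whose lengths multiply to about $Q^3$. The asymptotic large sieve of \cite{CIS} needs three of these lengths to have product larger than $Q$, and this can fail once $a\geq6$. We instead dualize only the longest sum. The average over $q$ then becomes a sum of Kloosterman sums, to which the Kuznetsov formula applies with the dual variable as the level. This step follows the treatment of unbalanced sums in \cite{CLMR6}.

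The large sieve for a fixed level, which is used in \cite{CLMR6}, is too weak here. For newforms of large level we use a large sieve over the levels, which we deduce from Young's large sieve for rationals \cite{Y3}. The forms of small level include the Eisenstein series that carry the off-diagonal main terms. To deal with them we multiply the moment by the Vandermonde determinant of the shifts, a device that Sawin \cite{Sa} used over function fields. Our weight functions then become antisymmetric. Since an $L$-function of degree two has at most two poles, an antisymmetric sum over three long variables has no main term. As a result, every term of $\mathcal M_\chi$ arises as a diagonal term.

\section{Functional equations}

Put $m=a+3$. Let $\eta>0$ be small in terms of $m$, let $K=\lceil10/\eta\rceil$, and suppose until the end of Section 4 that $h,h'\leq Q^\eta$. The number $\varepsilon>0$ is arbitrarily small in terms of $\eta$, and may change from line to line. We write $F\lesssim G$ if $F\ll Q^{O(\eta)}G$, with the constant in the exponent depending only on $m$.

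A \emph{weight} is a smooth function $w$ supported in $[1,2]$ with $w^{(j)}\ll_jQ^{(j+1)\varepsilon}$. Its Mellin transform $\tilde w(u)=\int w(x)x^{u-1}dx$ is entire, and integrals against it may be cut off at $|\im u|\leq Q^\varepsilon$ with a negligible error. We fix the parity $\fa$, write $\sum^\flat$ for a sum over primitive characters of that parity, and set
\begin{equation*}
\E\,F=\frac1Q\sum_qw_0\Big(\frac qQ\Big)\frac1{\varphi(q)}\sumb_{\chi\,(\mathrm{mod}\,q)}F(\chi),
\end{equation*}
where $w_0$ is an arbitrary weight.

For $\bu\in\mathbb C^m$ and a three-element subset $J$ of $\{1,\dots,m\}$, put
\begin{align*}
\mathcal L_\chi(\bu)&=\overline{\epsilon_\chi}^{\,3}\chi(h)\overline\chi(h')\prod_{i=1}^mL(\tfrac12+u_i,\chi),\\
\mathcal M_{\chi,J}(\bu)&=\mathcal D_q(\{u_i\}_{i\notin J},\{-u_j\}_{j\in J})\prod_{j\in J}\mathcal X_\chi(u_j).
\end{align*}
Let $\bz\in\mathbb C^m$ list the elements of $A$ and then those of $-B$, and let $\mathcal Y_\chi(s)=\prod_{\beta\in B}\mathcal X_\chi(\beta-s)$. The functional equation and the identity $\mathcal X_\chi(u)\mathcal X_\chi(-u)=1$ give
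\begin{equation}\label{sym}
\begin{split}
\mathcal L_\chi(A+s,B-s)&=\mathcal Y_\chi(s)\mathcal L_\chi(\bz+s),\\
\mathcal M_\chi(A+s,B-s)&=\mathcal Y_\chi(s)\sum_J\mathcal M_{\chi,J}(\bz+s).
\end{split}
\end{equation}

\begin{lemm}
If the elements of $A$ and $B$ have real part at least $-\frac15$, then
\begin{equation*}
\mathcal D_q(A,B)=\mathcal H(A,B)\prod_{\alpha\in A,\,\beta\in B}\zeta(1+\alpha+\beta),
\end{equation*}
where $\mathcal H$ is holomorphic and $\mathcal H\ll q^\varepsilon$, uniformly for all $h,h'\geq1$.
\end{lemm}
\begin{proof}
We may assume that $(hh',q)=1$. If $\nu_p$ is the exponent of $p$ in $h/h'$, then $\mathcal D_q(A,B)=\prod_{p\nmid q}I_p$, where, with $\ex(\theta)=e^{2\pi i\theta}$,
\begin{equation}\label{local}
I_p=\int_0^1\ex(\nu_p\theta)\prod_{\alpha\in A}\Big(1-\frac{\ex(\theta)}{p^{1/2+\alpha}}\Big)^{-1}\prod_{\beta\in B}\Big(1-\frac{\ex(-\theta)}{p^{1/2+\beta}}\Big)^{-1}d\theta.
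\end{equation}
This is $1+\sum_{\alpha,\beta}p^{-1-\alpha-\beta}+O(p^{-6/5})$ if $\nu_p=0$, and $O(p^{-3/10})$ otherwise.
\end{proof}

Let $\Delta(\bu)=\prod_{i<j}(u_j-u_i)$. By Lemma 1, $\Delta(\bu)\mathcal M_{\chi,J}(\bu)$ is holomorphic when $\re u_i\geq-\frac15$ for $i\notin J$ and $\re u_j\leq\frac15$ for $j\in J$. Its sum over $J$ is antisymmetric, so $\sum_J\mathcal M_{\chi,J}(\bu)$ is itself holomorphic for $|\re u_i|<\frac15$.

We call a weight $w$ \emph{admissible} if $\tilde w$ vanishes at $\frac12,\frac32,\dots,K+\frac12$.

\begin{lemm}
Let $w$ be admissible and let $\chi$ be primitive of conductor $q\asymp Q$. For $N>0$,
\begin{equation*}
\sum_n\frac{\chi(n)}{\sqrt n}w\Big(\frac nN\Big)=\epsilon_\chi\sum_r\frac{\overline\chi(r)}{\sqrt r}w^*\Big(\frac{rN}q\Big),\quad
w^*(x)=\frac1{2\pi i}\int_{(0)}\tilde w(u)q^u\mathcal X_\chi(u)x^udu.
\end{equation*}
The function $w^*$ depends only on $w$ and $\fa$. It satisfies $w^*(x)\ll Q^\varepsilon\min(x,1/x)^K$, and $w^*(x)\ll_j(x/Q^\varepsilon)^{-j}$ for every $j\geq1$.
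\end{lemm}
\begin{proof}
The identity is Mellin inversion followed by the functional equation. The bounds come from moving the contour, the integrand being holomorphic for $\re u\leq K$.
\end{proof}

Given admissible weights $w_1,\dots,w_m$, let $W(x_1,\dots,x_m)=\det(w_j(x_i))$. Its Mellin transform $\tilde W(\bu)=\det(\tilde w_j(u_i))$ is antisymmetric, hence divisible by $\Delta(\bu)$. For $\bN\in(0,\infty)^m$ we write $N=N_1\cdots N_m$ and $\bN^{\bu}=\prod N_i^{u_i}$, and define
\begin{align*}
\Theta_\chi(\bN)&=\overline{\epsilon_\chi}^{\,3}\chi(h)\overline\chi(h')\sum_{n_1,\dots,n_m}\frac{\chi(n_1\cdots n_m)}{\sqrt{n_1\cdots n_m}}W\Big(\frac{n_1}{N_1},\dots,\frac{n_m}{N_m}\Big),\\
\Theta_{\chi,J}(\bN)&=\frac1{(2\pi i)^m}\int_{(0)}\!\cdots\!\int_{(0)}\tilde W(\bu)\mathcal M_{\chi,J}(\bu)\bN^{\bu}d\bu.
\end{align*}
The sum $\Theta_\chi(\bN)$ vanishes if some $N_i<\frac12$, and by Lemma 2 it is negligible if some $N_i>Q^{1+\varepsilon}$. Moving each contour to $\re u_i=\pm\frac15$ gives
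\begin{equation}\label{corner}
\Theta_{\chi,J}(\bN)\ll Q^\varepsilon\rho_J^{-1/5},\quad\rho_J=\prod_{j\in J}\max\Big(\frac{N_j}Q,\frac Q{N_j}\Big)\prod_{i\notin J}\max\Big(N_i,\frac1{N_i}\Big).
\end{equation}
By Mellin inversion, for $|\re u_i|<\frac15$,
\begin{equation}\label{mellin}
\tilde W(\bu)\Big(\mathcal L_\chi(\bu)-\sum_J\mathcal M_{\chi,J}(\bu)\Big)=\int\Big(\Theta_\chi(\bN)-\sum_J\Theta_{\chi,J}(\bN)\Big)\bN^{-\bu}\prod_i\frac{dN_i}{N_i}.
\end{equation}

We also need some averages over characters. Let $S(x;q)$ be the Kloosterman sum $S(x,1;q)$, let $\mathfrak c_d(x)$ be the Ramanujan sum, and put
\begin{equation*}
S^*(x;q)=\frac1{\varphi(q)}\sums_{\chi\,(\mathrm{mod}\,q)}\tau(\overline\chi)^2\chi(x).
\end{equation*}
Detecting the parity, we have
\begin{equation}\label{parity}
\frac1{\varphi(q)}\sumb_{\chi\,(\mathrm{mod}\,q)}\overline{\epsilon_\chi}^{\,2}\chi(x)=\frac{(-1)^{\fa}S^*(x;q)+S^*(-x;q)}{2q}.
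\end{equation}

\begin{lemm}
For distinct positive integers $x$ and $y$,
\begin{equation}\label{orth}
\frac1Q\sum_{Q\leq q\leq2Q}\frac1{\varphi(q)}\bigg|\sumb_{\chi\,(\mathrm{mod}\,q)}\chi(x)\overline\chi(y)\bigg|\ll Q^{-1+\varepsilon}(xy)^\varepsilon.
\end{equation}
For every integer $x$,
\begin{gather}
\frac1{\varphi(q)}\sumb_{\chi\,(\mathrm{mod}\,q)}\overline{\epsilon_\chi}^{\,3}\chi(x)\ll q^{-1/2+\varepsilon},\label{deligne}\\
S^*(x;q)=\sum_{\substack{cd=q\\(c,d)=1}}\mu^2(d)\frac{\mathfrak c_d(x)}{\varphi(d)}S(x\overline d^{\,2};c),\label{k1}\\
S(x;q)=\sum_{\substack{cd=q\\(c,d)=1}}\mu(d)\frac{\mathfrak c_d(x)}{\varphi(d)}S^*(x\overline d^{\,2};c).\label{k2}
\end{gather}
\end{lemm}
\begin{proof}
By orthogonality the character sum in \eqref{orth} is at most $\sum_\pm\sum_{d|(q,x\pm y)}d$, and we sum this over $q$.

The sum $\varphi(q)^{-1}\sum^*\tau(\overline\chi)^3\chi(x)$ factors over the prime powers $p^j\|q$. Each factor differs by at most $1$ from a hyper-Kloosterman sum, which is $O(p^j)$ by \cite{De} and \cite{Sm}. This gives \eqref{deligne}.

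Both $S$ and $S^*$ satisfy $S(x;q_1q_2)=S(x\overline{q_2}^{\,2};q_1)S(x\overline{q_1}^{\,2};q_2)$ for coprime $q_1,q_2$. They agree modulo $p^j$ for $j\geq2$, while $S^*(x;p)=S(x;p)+\mathfrak c_p(x)/(p-1)$, whether or not $p|x$. This gives \eqref{k1} and \eqref{k2}.
\end{proof}

\section{Automorphic forms}

We use newform theory for cusp forms and Eisenstein series alike. For the latter, see \cite[Sections 8 and 9]{Y2}. All forms have trivial nebentypus, and holomorphic forms of weight $k$ are multiplied by $y^{k/2}$. Inner products on $\Gamma_0(\ell)\backslash\mathbb H$ are divided by the index $\nu(\ell)=|\mathbb P^1(\mathbb Z/\ell\mathbb Z)|$.

Let $\mathcal F(\ell)$ be the set of newforms of level $\ell$. It consists of Maass cusp forms, holomorphic cusp forms, and the Eisenstein series with $L(s,f)=L(s+it,\psi)L(s-it,\overline\psi)$, where $t>0$ and $\psi$ is primitive of conductor $\sqrt\ell$. Let $t_f$ be the spectral parameter, or the weight if $f$ is holomorphic, and let $\vartheta_f=|\im t_f|$. We normalize $f$ so that the coefficient of $\ex(nx)$, for $n\geq1$, is $\lambda_f(n)n^{-1/2}\mathcal W_f(ny)$. Here $\lambda_f(1)=1$, and
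\begin{equation*}
\mathcal W_f(y)=\sqrt{y\cosh\pi t_f}\,K_{it_f}(2\pi y)\qquad\text{or}\qquad\mathcal W_f(y)=\frac{(4\pi y)^{k/2}e^{-2\pi y}}{\sqrt{\Gamma(k)}}.
\end{equation*}
Let $df$ be the spectral measure on $\mathcal F(\ell)$, so that $\|\int b_ff\,df\|^2=\int|b_f|^2df$ in each weight. Thus a cusp form has mass $\|f\|^{-2}$.

We have $\vartheta_f\leq\frac14$, and the Satake parameters at $p$ are at most $p^{1/4}$ in size; see \cite{Ki} for stronger bounds. Put $\lambda_f^+(n)=\sum_{d|n}|\lambda_f(d)|$. The Rankin--Selberg bound (see \cite[Proposition 19.6]{DFI}) gives
\begin{equation}\label{rs}
\sum_{n\leq x}\lambda_f^+(n)\ll(\ell(1+|t_f|))^\varepsilon x^{1+\varepsilon}.
\end{equation}
The Hecke relation
\begin{equation}\label{hecke}
\lambda_f(xy)=\sum_{e|(x,y),\ (e,\ell)=1}\mu(e)\lambda_f(x/e)\lambda_f(y/e)
\end{equation}
shows that $\lambda_f^+(xy)\ll(xy)^\varepsilon x^{1/4}\lambda_f^+(y)$.

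Young's large sieve for rationals \cite[Theorem 1.3]{Y3} states, in its dual form, that
\begin{equation}\label{young}
\sum_{\substack{1\leq|xy|\leq N\\(x,y)=1}}\bigg|\sum_{q\leq H}\ \sums_{\chi\,(\mathrm{mod}\,q)}c_\chi\chi(x)\overline\chi(y)\bigg|^2\ll(H^2+N)^{1+\varepsilon}\sum|c_\chi|^2.
\end{equation}
We first transfer it to the projective line.

\begin{lemm}
For each $\ell\leq H$, let $\phi_\ell$ be a function on $\mathbb P^1(\mathbb Z/\ell\mathbb Z)$ with mean square $\|\phi_\ell\|^2$. Suppose that, for every prime $p|\ell$, it sums to zero on each fibre of the reduction modulo $\ell/p$. Then
\begin{equation*}
\sum_{\substack{|xy|\leq N\\(x,y)=1}}\Big|\sum_{\ell\leq H}\phi_\ell(x:y)\Big|^2\ll(H^2+N)^{1+\varepsilon}\sum_{\ell\leq H}\|\phi_\ell\|^2.
\end{equation*}
\end{lemm}
\begin{proof}
The four terms with $xy=0$ are acceptable, since $|\phi_\ell|^2\leq\nu(\ell)\|\phi_\ell\|^2$.

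Divide $\mathbb P^1(\mathbb Z/\ell\mathbb Z)$ into strata according to the coprime integers $d_1=(x,\ell)$ and $d_2=(y,\ell)$, and write $\ell=d_1d_2\ell'$. The ratio of $x'=x/d_1$ to $y'=y/d_2$ identifies a stratum with $(\mathbb Z/\ell'\mathbb Z)^\times$. A coprime pair with $d_1|x$ and $d_2|y$ lies in this stratum exactly when $(x'y',\ell')=1$. Hence there is an expansion
\begin{equation*}
\phi_\ell(x:y)=\sum_{\substack{d_1d_2\ell'=\ell\\d_1|x,\ d_2|y}}\ \sum_{\chi\,(\mathrm{mod}\,\ell')}c_\ell(d_1,d_2,\chi)\chi(x')\overline\chi(y').
\end{equation*}
We put $c_\ell(d_1,d_2,\chi)=0$ if $(d_1,d_2)>1$. By Parseval's identity,
\begin{equation}\label{pars}
\sum_{d_1,d_2,\chi}\frac{|c_\ell(d_1,d_2,\chi)|^2}{d_1d_2}\ll\ell^\varepsilon\|\phi_\ell\|^2.
\end{equation}

Suppose that $\chi$ is induced by a character $\chi'$ modulo $\ell'/p$. If $p^2|\ell'$, the fibres that meet the stratum lie inside it and $\chi$ is constant on each of them, so $c_\ell(d_1,d_2,\chi)=0$. If $p\|\ell'$, each such fibre consists of $p-1$ points of the stratum, together with one point from each of the strata $(pd_1,d_2)$ and $(d_1,pd_2)$ that exists. The hypothesis then gives
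\begin{equation*}
(p-1)|c_\ell(d_1,d_2,\chi)|\leq|c_\ell(pd_1,d_2,\chi')|+|c_\ell(d_1,pd_2,\chi')|.
\end{equation*}
So if $\chi$ is induced by the primitive character $\chi^*$ modulo $\ell'/e$, then
\begin{equation}\label{impr}
|c_\ell(d_1,d_2,\chi)|\leq\frac1{\varphi(e)}\sum_{e_1e_2=e}|c_\ell(d_1e_1,d_2e_2,\chi^*)|.
\end{equation}

Now arrange $\sum_\ell\phi_\ell(x:y)$ as a sum over $d_1$, $d_2$, $e$ and $\chi^*$. Apply Cauchy's inequality in $d_1|x$ and $d_2|y$, and in $e$ with the weights $1/e$. The condition $(x'y',e)=1$ can then be dropped by positivity. By \eqref{young}, applied to the sum over $x'$ and $y'$, the terms with $xy\neq0$ contribute
\begin{equation*}
\ll(H^2+N)^{1+\varepsilon}\sum_{d_1,d_2,e,\chi^*}\frac e{d_1d_2}|c_\ell(d_1,d_2,\chi)|^2.
\end{equation*}
We finish by inserting \eqref{impr} and then \eqref{pars}.
\end{proof}

\begin{lemm}
For $H,N,T,Y\geq1$ and any complex numbers $c_n$,
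\begin{equation*}
\sum_{\ell\leq H}\int_{\substack{f\in\mathcal F(\ell)\\|t_f|\leq T}}Y^{2\vartheta_f}\Big|\sum_{n\leq N}c_n\lambda_f(n)\Big|^2df\ll T^{O(1)}(H^2+NY)^{1+\varepsilon}\sum_{n\leq N}|c_n|^2.
\end{equation*}
\end{lemm}
\begin{proof}
We treat each weight separately. Let $F_\ell=\int_{\mathcal F(\ell)}b_ff\,df$. For fixed $z$ and $g\in SL_2(\mathbb Z)$, the value $(F_\ell|g)(z)$ depends only on the bottom row $(c:d)$ of $g$ in $\mathbb P^1(\mathbb Z/\ell\mathbb Z)$. This function satisfies the hypothesis of Lemma 4, because newforms have trace zero to every lower level. Its mean square integrates to $\|F_\ell\|^2$ as $z$ runs over the standard fundamental domain.

In that domain $|cz+d|^2\gg|cd|\im z$, so $\im gz\geq y_0$ implies that $|cd|\ll1/y_0$. We tile the strip $0\leq x\leq1$, $y\geq y_0$ by translates of the domain and apply Lemma 4 at each $z$. For $y_0\leq1$ this gives
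\begin{equation*}
\int_{y_0}^\infty\int_0^1\Big|\sum_{\ell\leq H}F_\ell(z)\Big|^2\frac{dx\,dy}{y^2}\ll(H^2+1/y_0)^{1+\varepsilon}\sum_{\ell\leq H}\int|b_f|^2df.
\end{equation*}
Let $\psi$ be real and bounded, with compact support in $[y_1,\infty)$, where $y_1\leq1$. Put $I(f)=\int\psi\mathcal W_f\,y^{-2}dy$. We integrate $\sum F_\ell$ against $\sum c_nn^{-1/2}\psi(ny)\ex(-nx)$ over the strip with $y_0=y_1/N$. Cauchy's inequality and duality give
\begin{equation*}
\sum_{\ell\leq H}\int|I(f)|^2\Big|\sum_{n\leq N}c_n\lambda_f(n)\Big|^2df\ll(H^2+N/y_1)^{1+\varepsilon}\int\psi^2\frac{dy}{y^2}\ \sum|c_n|^2.
\end{equation*}

If $\vartheta_f=0$ and $|t_f|\leq T$, the Mellin transforms of $\mathcal W_f$ and $\mathcal W_f^2$, which are quotients of gamma functions, show that
\begin{equation*}
\int_0^\infty\mathcal W_f\,dy\gg1,\qquad\int_0^\infty\mathcal W_f^2\,\frac{dy}y\ll1,\qquad\int_0^\infty\mathcal W_f^2\,y^2dy\ll T^3.
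\end{equation*}
Thus $I(f)\gg1$ if $\psi(y)=y^2$ on $[1/C,CT^3]$ and $\psi=0$ elsewhere, for a large constant $C$. If $\vartheta_f>0$, we take $\psi$ to be the indicator function of $[1/Y,2/Y]$. Then $I(f)\gg Y^{1/2+\vartheta_f}$ and $\int\psi^2y^{-2}dy\leq Y$.
\end{proof}

Next we put the Kuznetsov formula in terms of newforms. As usual, $\lambda_f(n/g)=0$ unless $g|n$.

\begin{lemm}
Let $\fn\leq Q^{O(1)}$ and $Q^{-O(1)}\leq\xi\lesssim1$. Let $\phi$ be supported on $x\asymp\xi$, with $x^j\phi^{(j)}(x)\ll_jQ^{(j+1)\varepsilon}$. Then for $n\geq1$,
\begin{equation*}
\sum_{(c,\fn)=1}\frac{S(\pm n\overline\fn;c)}{c\sqrt\fn}\phi\Big(\frac{4\pi\sqrt n}{c\sqrt\fn}\Big)=\frac1\fn\sum_{\ell eg=\fn}\sqrt{\frac ge}\int_{\mathcal F(\ell)}\Phi(f,e,g)\lambda_f(n/g)\,df.
\end{equation*}
Here $\Phi$ does not depend on $n$, and for some $T\lesssim1$ and every fixed $j$,
\begin{equation*}
\Phi(f,e,g)\lesssim\lambda_f^+(e)\max(1,1/\xi)^{2\vartheta_f}(1+|t_f|/T)^{-j}.
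\end{equation*}
\end{lemm}
\begin{proof}
The sums on the left are the Kloosterman sums of $\Gamma_0(\fn)$ for the cusps $\infty$ and $0$, with the Fricke involution $\sigma$ as scaling matrix \cite{KY}. By the Kuznetsov formula \cite[Theorem 1]{DI}, the left side equals
\begin{equation*}
\frac1{\nu(\fn)}\sum_{\ell|\fn}\int_{\mathcal F(\ell)}\phi^\pm(f)\sum_F\lambda_F(n)\overline{\lambda_{F|\sigma}(1)}\,df.
\end{equation*}
Here $F$ runs over an orthogonal basis for the span of the forms $f(ez)$ with $e|\fn/\ell$, each $F$ having the same norm as $f$. For Eisenstein series this refers to the formal inner product of \cite{Y2}. The coefficients of $F=f(ez)$ are $\lambda_F(n)=\sqrt e\,\lambda_f(n/e)$. The Bessel transforms satisfy
\begin{equation*}
\phi^\pm(f)\lesssim\max(1,1/\xi)^{2\vartheta_f}(1+|t_f|/T)^{-j}.
\end{equation*}
This follows from \cite[Lemma 1]{BHM} when $\vartheta_f=0$, and from the size of the Bessel functions near the origin otherwise.

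Since $\sigma$ is a unitary involution, the sum over $F$ is the $n$-th coefficient of $F_0|\sigma$, where $F_0=\sum_ex(e)f(ez)$ represents the functional $F\mapsto\lambda_F(1)$. The involution sends $f(ez)$ to $\pm f(gz)$, where $\ell eg=\fn$. So it is enough to show that $x(e)\ll\fn^\varepsilon\lambda_f^+(e)/\sqrt e$.

The Gram matrix of the $f(ez)$ is a tensor product over the prime powers $p^j\|\fn/\ell$, so we may work at one such prime. Let
\begin{equation*}
E(v)=1-\lambda_f(p)p^{-1/2}v+\mathbf 1_{p\nmid\ell}\,p^{-1}v^2.
\end{equation*}
By the Rankin--Selberg method, the norm of $\sum_{i\leq j}x_if(p^iz)$ relative to that of $f$ is $\|P/E\|/\|1/E\|$, where $P(v)=\sum x_iv^i$ and the norms are taken in $L^2$ of the unit circle. The functional is $P\mapsto P(0)$. If $j\geq\deg E$, it is represented by $P=\|1/E\|^2E$, and $\|1/E\|\ll1$. In the only other case, $j=1$ and $p\nmid\ell$, it is represented by $P=(1-\varrho v)/(1-\varrho^2)$, where $\varrho=\lambda_f(p)\sqrt p/(p+1)$ and $|\varrho|<0.96$. In both cases $x_i\ll\lambda_f^+(p^i)p^{-i/2}$.
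\end{proof}

The last lemma is where antisymmetry removes the Eisenstein main terms.

\begin{lemm}
Let $f\in\mathcal F(\ell)$, and let $W=\det(w_j(x_i))$ be a $3\times3$ determinant of weights. Let $u,v$ be positive integers and $M_1,M_2,M_3\geq M_0\geq1$, with all these parameters, as well as $\ell$ and $|t_f|$, at most $Q^{O(1)}$. Then
\begin{multline*}
\sum_{(n_1n_2n_3,v)=1}W\Big(\frac{n_1}{M_1},\frac{n_2}{M_2},\frac{n_3}{M_3}\Big)\lambda_f(un_1n_2n_3)\\
\ll Q^\varepsilon(\ell(1+|t_f|))^{O(1)}\lambda_f^+(u)\frac{M_1M_2M_3}{M_0^{1/10}}.
\end{multline*}
\end{lemm}
\begin{proof}
We have
\begin{equation*}
\sum_{(n_1n_2n_3,v)=1}\frac{\lambda_f(un_1n_2n_3)}{n_1^{s_1}n_2^{s_2}n_3^{s_3}}=F(s_1,s_2,s_3)\prod_{i=1}^3L(s_i,f),
\end{equation*}
where $F$ is an Euler product. For $\re s_i\geq\frac9{10}$, its factors at $p\nmid uv$ are $1+O(p^{-13/10})$. By \eqref{hecke}, the others are $O(\lambda_f^+(p^j))$, where $p^j\|u$. So $F$ is holomorphic and $O(Q^\varepsilon\lambda_f^+(u))$ in this region.

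Apply Mellin inversion. The function $L(s,f)$ is entire unless $f$ is an Eisenstein series of level one, when it has simple poles at $1\pm it_f$. We replace each contour by the line $\re s_i=\frac9{10}$ together with the boundary of the rectangle $|\re s_i-1|\leq1/\log Q$, $|\im s_i|\leq|t_f|+1$. The integral over three rectangles is a sum of residues at points with every $s_i\in\{1\pm it_f\}$. Two coordinates of such a point coincide, so $\tilde W$ vanishes there and this integral is zero. In each remaining term some variable has real part $\frac9{10}$, and the convexity bound gives the estimate.
\end{proof}

\section{Proof of Theorem 1}

The proof consists of three propositions. The first is the main estimate. In it we assume that
\begin{equation}\label{range}
\begin{gathered}
Q^{1+\eta}\geq N_1\geq\dots\geq N_m\geq\tfrac12,\qquad N_1\geq Q^{1/(2m)},\\
N\leq Q^{3+\eta},\qquad N_1N_2N_3\leq Q^{5/2}.
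\end{gathered}
\end{equation}

\begin{prop}
Assume \eqref{range}. Let $R\geq1$ satisfy $R=Q^{1+O(\eta)}/N_1$, and let $|b_r|\leq1$ be supported on $[R,2R]$. Let $W$ be an $(m-1)\times(m-1)$ determinant of weights, and put $M=hN/N_1$ and
\begin{equation*}
\alpha_n=\sum_{hn_2\cdots n_m=n}W\Big(\frac{n_2}{N_2},\dots,\frac{n_m}{N_m}\Big).
\end{equation*}
Then, for some $c_0>0$ depending only on $m$,
\begin{equation*}
\mathcal S=\frac1{Q^2\sqrt{RM}}\sum_qw_0\Big(\frac qQ\Big)\sum_{(r,q)=1}b_r\sum_n\alpha_nS^*(\pm n\overline r;q)\lesssim Q^{-c_0}.
\end{equation*}
\end{prop}
\begin{proof}
Expand the determinant and divide the variables into two groups. This writes $\alpha_n$ as a sum of $O(1)$ convolutions $\sum_{uv=n}\beta_u\gamma_v$, where $\beta_u,\gamma_v\lesssim1$ are supported on $u\asymp M_1$ and $v\asymp M_2$, and $M_1M_2=M$. Each step in the sequence of products $1,N_2,N_2N_3,\dots$ multiplies by at most $N_1$. Stopping at the first product that is at least $N/(N_1Q^2)$, or at least $\sqrt N/N_1$, we can arrange respectively that
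\begin{equation}\label{split}
\text{(i)}\ \ M_1\lesssim Q,\ M_2\lesssim Q^2,\qquad\text{or}\qquad\text{(ii)}\ \ M_1,M_2\lesssim\sqrt N.
\end{equation}
Put $\kappa=1/(4m)$ and let $1\leq D\leq Q^{\kappa/4}$. We insert \eqref{k1} and write $\mathcal S=\mathcal S_1+\mathcal S_2$, according as $d\leq D$ or $d>D$.

\emph{The terms with $d>D$.} We use \eqref{k2} to return to primitive characters, and we write $\mathfrak c_d(n)=\sum_{d'|(d,n)}d'\mu(d/d')$. This gives
\begin{equation*}
\mathcal S_2\lesssim\frac1{Q^2\sqrt{RM}}\sum_{\substack{D<d\leq2Q\\d'|d}}\frac{d'}d\sum_{c\leq2Q/d}\ \sums_{\chi\,(\mathrm{mod}\,c)}\Big|\sum_{(r,d)=1}\overline{b_r}\chi(r)\Big|\Big|\sum_{d'|n}\alpha_n\chi(n)\Big|.
\end{equation*}
Use the factorization \eqref{split}(i). Once $d_1=(u,d')$ is fixed, the condition $d'|uv$ says that $d'/d_1$ divides $v$. We group $r$ with $u/d_1$ and apply Cauchy's inequality and the classical large sieve. The sum over $c$ and $\chi$ is then
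\begin{equation*}
\lesssim\bigg(\frac{Q^2}d+\sqrt{\frac{RM}{d'}}\bigg)\sqrt{\frac{RM}{d'}}.
\end{equation*}
Since $RM\lesssim Q^4/N_1^2$, we obtain
\begin{equation}\label{s2}
\mathcal S_2\lesssim D^{-1/2}+N_1^{-1}.
\end{equation}

\emph{Spectral expansion of the terms with $d\leq D$.} From here up to and including \eqref{small}, the symbol $\lesssim$ also suppresses a factor $D^{O(1)}$. It is enough to fix $d\leq D$ and $d'|d$, and to bound
\begin{equation*}
\mathcal S'=\frac1{Q^2\sqrt{RM}}\sum_{(r,d)=1}b_r\sum_{d'|n}\alpha_n\sum_{(c,rd)=1}w_0\Big(\frac{cd}Q\Big)S(\pm n\overline{rd^2};c).
\end{equation*}
Let $\fn=rd^2$. On the support of the sum, $x=4\pi\sqrt n/(c\sqrt\fn)$ has order
\begin{equation*}
\xi=\frac1Q\sqrt{\frac MR}=\Big(\frac N{Q^3}\Big)^{1/2}Q^{O(\eta)}\lesssim1.
\end{equation*}
Insert a smooth cut-off to $x\asymp\xi$ which equals $1$ on this support. Then apply Mellin inversion to $(cd/Q)w_0(cd/Q)$, noting that $cd=4\pi x^{-1}\sqrt{n/r}$. This separates $x$, $n$ and $r$ at the cost of imaginary powers of height at most $Q^\varepsilon$. The power of $n$ is absorbed into the weights, and $W$ remains a determinant.

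We now apply Lemma 6. The forms with $|t_f|>TQ^\varepsilon$ are negligible by Lemma 5, so all integrals below are restricted to $|t_f|\lesssim1$. Summing over $e$ by \eqref{rs}, we find that
\begin{equation}\label{spec}
\mathcal S'\lesssim\frac1{Q\sqrt{RM}}\sum_{\ell g\leq2RD^2}\frac1{\sqrt\ell}\int_{\mathcal F(\ell)}Y^{2\vartheta_f}|\mathcal A_f(g)|\,df+\frac1Q
\end{equation}
for some $\alpha_n$ of the same form, where
\begin{equation*}
Y=\max(1,1/\xi),\qquad\mathcal A_f(g)=\sum_{g|n,\ d'|n}\alpha_n\lambda_f(n/g).
\end{equation*}
We divide the levels $\ell$ at a point $H_0\geq1$.

\emph{Large levels.} Consider $H<\ell\leq2H$, where $H_0\leq H\lesssim R$. Use the factorization \eqref{split}(ii), fix the greatest common divisor of $u$ and $[g,d']$, and apply \eqref{hecke}. This writes $\mathcal A_f(g)$ as a sum over $e$ coprime to $\ell$ of $O(Q^\varepsilon)$ products of two linear forms in the $\lambda_f(n)$. Their coefficients are $\lesssim1$ and do not depend on $f$. Each has length $\lesssim\sqrt N$, and the product of the two lengths is $\ll M/(ge^2)$. Also $Y\sqrt N\lesssim Q^{3/2}$ and $Y\sqrt M\lesssim Q\sqrt R$. So Cauchy's inequality and Lemma 5 give
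\begin{equation*}
\sum_{H<\ell\leq2H}\int_{\mathcal F(\ell)}Y^{2\vartheta_f}|\mathcal A_f(g)|\,df\lesssim\sqrt{\frac Mg}\bigg(H^2+HQ^{3/4}+Q\sqrt{\frac Rg}\bigg).
\end{equation*}
After summing over $g\lesssim R/H$, these levels contribute to \eqref{spec} an amount
\begin{equation}\label{large}
\lesssim\frac HQ+Q^{-1/4}+H^{-1/2}\lesssim Q^{-1/(2m)}+H_0^{-1/2}.
\end{equation}

\emph{Small levels.} Let $\ell\leq H_0$. By \eqref{rs} we always have $\mathcal A_f(g)\lesssim M/g$. We claim that
\begin{equation}\label{claim}
\mathcal A_f(g)\lesssim H_0^{O(1)}Q^{-\kappa/10}\frac Mg\qquad\text{if }N>Q^{3-\kappa}.
\end{equation}
Write $n_i=g_in_i'$, where $g_i|(gd')^\infty$ and $(n_i',gd')=1$. There are $O(Q^\varepsilon)$ choices of $g_2,\dots,g_m$, and the conditions $g|n$ and $d'|n$ depend only on this choice. In particular $hg_2\cdots g_m=gu_0$ for an integer $u_0$. Each choice contributes $\lesssim u_0^{-3/4}M/g$ by \eqref{rs}, so we may assume that $u_0\leq Q^\kappa$. As $g\leq2RD^2$ and $\eta$ is small, we then have $g_2\cdots g_m\leq Q^{1+2\kappa}/N_1$.

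At least three of the numbers $N_i/g_i$ exceed $Q^\kappa$. For if this held at most for the indices $i$ and $j$, we would have
\begin{equation*}
\frac N{N_1N_iN_j}\leq Q^{(m-3)\kappa}\,\frac{Q^{1+2\kappa}}{N_1}.
\end{equation*}
Then $N_iN_j\geq Q^{2-m\kappa}=Q^{7/4}$, and so $N_1N_2N_3\geq Q^{21/8}$, contrary to \eqref{range}.

We fix the other variables $n_i'$, expand $W$ in its $3\times3$ minors in the three long variables, and apply Lemma 7 with $v=gd'$ and $M_0=Q^\kappa$. Summing over the other variables by \eqref{rs} proves \eqref{claim}.

By Lemma 5, the forms in question have total measure $\lesssim H_0^2$. Moreover $M/(Q\sqrt{RM})=\xi$ and $\xi Y^{2\vartheta_f}\leq\xi Y^{1/2}\lesssim(N/Q^3)^{1/4}$. We use the trivial bound if $N\leq Q^{3-\kappa}$, and \eqref{claim} otherwise. In either case the levels $\ell\leq H_0$ contribute to \eqref{spec} an amount
\begin{equation}\label{small}
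\lesssim H_0^{O(1)}Q^{-\kappa/10}.
\end{equation}

Together, \eqref{s2}, \eqref{large} and \eqref{small} give
\begin{equation*}
\mathcal S\lesssim D^{-1/2}+D^{O(1)}\big(H_0^{-1/2}+H_0^{O(1)}Q^{-\kappa/10}\big).
\end{equation*}
We take $H_0$ to be a small power of $Q$ and $D$ to be a smaller one, with exponents depending only on $m$.
\end{proof}

\begin{prop}
Let $w_1,\dots,w_m$ be admissible, let $Q^{-1}\leq N_i\leq Q^2$ for each $i$, and let $N\leq Q^{3+\eta}$. Then, for some $c_0>0$ depending only on $m$,
\begin{equation*}
\E\Big(\Theta_\chi(\bN)-\sum_J\Theta_{\chi,J}(\bN)\Big)\lesssim Q^{-c_0}.
\end{equation*}
\end{prop}
\begin{proof}
By antisymmetry we may assume that $N_1\geq\dots\geq N_m$.

Suppose first that $N_1N_2N_3>Q^{5/2}$, and let $J_0=\{1,2,3\}$. We apply Lemma 2 to the sums over $n_1$, $n_2$ and $n_3$. The root numbers cancel, leaving a sum of terms $\chi(hn)\overline\chi(h'n')$, where $n=n_4\cdots n_m$ and $n'$ is the product of the dual variables. The terms with $hn=h'n'$ give the integral that defines $\Theta_{\chi,J_0}(\bN)$, taken on the lines $\re u_j=-1$ for $j\leq3$ and $\re u_i=1$ for $i>3$. These lines can be moved to the imaginary axes without meeting a pole. By \eqref{orth}, the other terms contribute
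\begin{equation*}
\lesssim\frac1Q\Big(\frac{Q^3}{N_1N_2N_3}\Big)^{1/2}(N_4\cdots N_m)^{1/2}\lesssim Q^{-1/2}.
\end{equation*}
For $J\neq J_0$ we have $\rho_J\geq Q/(N_4\cdots N_m)\geq Q^{1/2-\eta}$, so $\Theta_{\chi,J}(\bN)\lesssim Q^{-1/10}$ by \eqref{corner}.

Now suppose that $N_1N_2N_3\leq Q^{5/2}$. Then $\rho_J\geq Q^{1/2}$ for every $J$, and it remains to bound $\E\,\Theta_\chi(\bN)$. We may assume that $\frac12\leq N_i\leq Q^{1+\eta}$ for each $i$. If $N_1<Q^{1/(2m)}$, then $N\leq Q^{1/2}$, and \eqref{deligne} gives the bound $\lesssim Q^{-1/4}$.

Otherwise \eqref{range} holds. We expand $W$ along its first row and apply Lemma 2 to the sum over $n_1$ alone. Since $K\eta\geq10$, the terms for which $rN_1/Q$ lies outside $[Q^{-\eta},Q^\eta]$ contribute $O(1/Q)$. We divide the other $r$ into dyadic ranges, and separate $r$ from $q$ by the integral that defines $w^*$. The remaining power of the root number is $\overline{\epsilon_\chi}^{\,2}$, so \eqref{parity} applies. We absorb the factors $n_i^{-1/2}$ into the weights and rename $h'r$ as $r$. This leads to sums of the form treated in Proposition 1.
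\end{proof}

\begin{prop}
Let $\Omega(s)$ be holomorphic for $0<\re s<\frac12$, and let it decay faster than any power of $|s|$ on closed substrips. Let $A$ and $B$ be as in Theorem 1, and put
\begin{equation*}
\mathcal E(s)=\big\langle\mathcal L_\chi(A+s,B-s)-\mathcal M_\chi(A+s,B-s)\big\rangle.
\end{equation*}
If $\eta$ is small enough in terms of $m$, then
\begin{equation*}
\mathcal I(\bz)=\int_{(1/10)}\Omega(s)\mathcal E(s)\,ds\ll Q^{-\eta/6}.
\end{equation*}
\end{prop}
\begin{proof}
We treat the two parities separately, and move the contour to $\re s=\varepsilon$. Fix a smooth $w$ supported in $[1,2]$ with $\tilde w(0)=1$. Let $\Pi(u)=\prod_{l=0}^K(u-\frac12-l)$, and define $w_1,\dots,w_m$ by
\begin{equation*}
\tilde w_j(u)=u^{j-1}\Pi(u)\tilde w(u-s).
\end{equation*}
Each $w_j$ is obtained from $x^{-s}w(x)$ by a differential operator. It is entire in $s$, and it is an admissible weight when $|\im s|\leq Q^\varepsilon$. Larger values of $|\im s|$ are negligible throughout, by the decay of $\Omega$. Now
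\begin{equation*}
\tilde W(\bz+s)=\Delta(\bz)\prod_i\Pi(z_i+s)\tilde w(z_i),
\end{equation*}
and the product over $i$ is $\gg1$ for $0\leq\re s\leq\frac12-\varepsilon$. By \eqref{sym} and \eqref{mellin}, the contribution of our parity to $\Delta(\bz)\mathcal I(\bz)$ is $Q/C_Q$ times
\begin{equation*}
\int\!\!\int_{(\varepsilon)}\frac{\Omega(s)\,\bN^{-\bz-s}}{\prod_i\Pi(z_i+s)\tilde w(z_i)}\,\E\bigg(\mathcal Y_\chi(s)\Big(\Theta_\chi(\bN)-\sum_J\Theta_{\chi,J}(\bN)\Big)\bigg)ds\prod_i\frac{dN_i}{N_i},
\end{equation*}
with $w_0=\Psi$. The factor $\mathcal Y_\chi(s)$ depends on $q$ only through a power of $q$, which can be absorbed into $w_0$.

Outside the box $[Q^{-1},Q^2]^m$, the term $\Theta_\chi$ is negligible and every $\rho_J\geq Q$. By \eqref{corner} this region contributes $O(Q^{-1/6})$. The part of the box with $N\leq Q^{3+\eta}$ contributes $\lesssim Q^{-c_0}$ by Proposition 2. In the rest of the box $\rho_J\geq N/Q^3>Q^\eta$, so the terms $\Theta_{\chi,J}$ contribute $O(Q^{-\eta/5+\varepsilon})$.

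There remains $\Theta_\chi(\bN)$ with $N>Q^{3+\eta}$, and we may assume that $\frac12\leq N_i\leq Q^{1+\varepsilon}$. We divide the variables into two groups, each with product at most $Q^\varepsilon\sqrt{NQ}$. The classical large sieve gives
\begin{equation*}
\E\,|\Theta_\chi(\bN)|\ll Q^\varepsilon\bigg(\Big(\frac N{Q^3}\Big)^{1/4}+\frac{N^{1/2}}{Q^2}\bigg).
\end{equation*}
For this term we move the contour to $\re s=\frac12-\varepsilon$, where $\mathcal Y_\chi(s)N^{-s}\ll Q^\varepsilon(Q^3/N)^{1/2}$. Its contribution is therefore $O(Q^{-\eta/4+\varepsilon})$.

For small $\eta$ we have shown that $\Delta(\bz)\mathcal I(\bz)\ll Q^{-\eta/5+\varepsilon}$ whenever $z_i\ll1/\log Q$. The function $\mathcal I$ is holomorphic in $\bz$. On the torus $|z_j|=jC/\log Q$, with $C$ a large constant, we have $\Delta(\bz)\gg Q^{-\varepsilon}$. The maximum principle now gives the proposition.
\end{proof}

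To obtain Theorem 1, we take $\Omega(s)=\omega(-is)$ in Proposition 3 and move the contour to $\re s=0$. The theorem holds with $\delta=\eta/6$.

\section{Proof of Theorem 2}

Let $h=h'=1$. We evaluate $\mathcal M_\chi(A+it,B-it)$ at $\bz=0$ as its mean over the torus $z_j=v_j/\log q$, $|v_j|=j$. On this torus it is $O((1+|t|)(\log Q)^{O(1)})$, so we may restrict to $|t|\leq\log Q$. There, uniformly,
\begin{equation*}
\mathcal X_\chi(z_j+it)\sim\mathcal X_\chi(it)e^{-v_j},\qquad\zeta(1+z_i-z_j)\sim\frac{\log q}{v_i-v_j}.
\end{equation*}
The Euler product $\mathcal H$ of Lemma 1 does not depend on $t$. Since $\sum_{p|q}(\log p)/p\ll\log\log q$, it is asymptotic to its value at the origin, which is $\mathcal H_0=E(a)\prod_{p|q}E_p(a)^{-1}$. By \eqref{sym}, the value at $\bz=0$ is therefore
\begin{equation}\label{lead}
(F(0)+o(1))\,\mathcal H_0\,(\log q)^{3a},
\end{equation}
where $F$ is the entire function
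\begin{equation*}
F(\mathbf v)=\sum_J\prod_{j\in J}\bigg(e^{-v_j}\prod_{i\notin J}\frac1{v_i-v_j}\bigg).
\end{equation*}

To find $F(0)$, we use the expansion of the Schur polynomial
\begin{equation*}
s_{(n,n,n)}(x_1,\dots,x_m)=\sum_J\prod_{j\in J}\bigg(x_j^n\prod_{i\notin J}\frac1{1-x_i/x_j}\bigg).
\end{equation*}
With $x_i=e^{-v_i/n}$, this is $n^{3a}(F(\mathbf v)+o(1))$ on the torus as $n\rightarrow\infty$. Taking the mean and using Weyl's dimension formula, we get
\begin{equation*}
F(0)=\prod_{j\leq3<i\leq m}\frac1{i-j}=\frac2{a!\,(a+1)!\,(a+2)!}=\frac{G(a+1)G(4)}{G(a+4)}.
\end{equation*}
Theorem 2 is now a consequence of Theorem 1 and \eqref{lead}. We note that $F(0)=42/9!$ when $a=3$.

\section{Proof of Theorem 3}

Let $a=3$. The function $\mathcal E(s)$ of Proposition 3 is holomorphic and of polynomial growth for $|\re s|\leq\frac1{10}$. Hence
\begin{equation*}
\mathcal E(0)=\frac1{2\pi i}\int_{(1/10)}\big(\mathcal E(s)+\mathcal E(-s)\big)e^{s^2}\frac{ds}s.
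\end{equation*}
On replacing $\chi$ by $\overline\chi$, we see that $\mathcal E(-s)$ is the function $\mathcal E(s)$ formed with $(B,A,h',h)$ in place of $(A,B,h,h')$. Because $|A|=3$, Proposition 3 applies to both terms, with $\Omega(s)=e^{s^2}/s$. Thus $\mathcal E(0)\ll Q^{-\eta/6}$, which is Theorem 3.

\section{Proof of Theorem 4}

By \eqref{hybrid} we may replace $Z_X(\chi)$ by $L(\frac12,\chi)/P_X(\chi)$. Write
\begin{equation*}
P_X(\chi)^{-3}=\prod_{p\leq X}P_{X,p}(\chi(p))^{-3}=\sum_n\frac{c_n\chi(n)}{\sqrt n},\qquad P_{X,p}(x)=\exp\bigg(\sum_{p^j\leq X}\frac{x^j}{jp^{j/2}}\bigg).
\end{equation*}
The $c_n$ are real, bounded by $d_3(n)$, and supported on integers with no prime factor above $X$. So
\begin{equation*}
\sum_n|c_n|n^{-1/2+\varepsilon_0/4}\leq\exp\big(O(X^{1/2+\varepsilon_0/4})\big)=Q^{o(1)}.
\end{equation*}
In particular, the terms $n>Q^\delta$ in $\sum|c_n|/\sqrt n$ add up to a negative power of $Q$. With all shifts zero, $\mathcal M_\chi\ll Q^\varepsilon$ for all $h,h'$, by Lemma 1 and the maximum principle. Also $\langle|L(\frac12,\chi)|^6\rangle\ll Q^\varepsilon$ by Theorem 3. We may therefore apply Theorem 3 when $h,h'\leq Q^\delta$ and discard the other terms on both sides, to obtain
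\begin{equation}\label{twist}
\big\langle|L(\tfrac12,\chi)/P_X(\chi)|^6\big\rangle=\bigg\langle\sum_{h,h'}\frac{c_hc_{h'}}{\sqrt{hh'}}\mathcal M_\chi(\{0,0,0\},\{0,0,0\})\bigg\rangle+o(1).
\end{equation}

The effect of the sum over $h$ and $h'$ is to replace $\ex(\nu_p\theta)$ in \eqref{local} by $|P_{X,p}(\ex(\theta))|^{-6}$, for $p\leq X$. Call the resulting integral $I_p'$. It is $1+O(1/p)$ when the shifts are at most $1/(10\log p)$ in size. At zero shifts,
\begin{equation*}
1\leq I_p'=\int_0^1\exp\bigg(6\sum_{p^j>X}\frac{\cos2\pi j\theta}{jp^{j/2}}\bigg)d\theta=1+O\big(\min(X^{-1},p^{-2})\big).
\end{equation*}
So shifts of size $O(1/\log Q)$ change $I_p'$ by a factor $1+O(\log p/(p\log Q))$, and the product of these factors over $p\leq X$ is $1+o(1)$. The argument for \eqref{lead} therefore applies, with
\begin{equation*}
\mathcal H_0\sim\prod_{p\leq X}\Big(1-\frac1p\Big)^9\prod_{\substack{p>X\\p|q}}E_p(3)^{-1}\sim(e^\gamma\log X)^{-9}\prod_{\substack{p>X\\p|q}}E_p(3)^{-1}.
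\end{equation*}
The last product lies between $0$ and $1$. Its average is $1+O(1/X)$, because
\begin{equation}\label{tail}
\Big\langle\sum_{p>X,\ p|q}\frac1p\Big\rangle\ll\sum_{p>X}\frac1{p^2}\ll\frac1X.
\end{equation}
Together with \eqref{twist}, this proves the first assertion of Theorem 4.

For the second, Theorem 3 and \eqref{lead} give
\begin{equation*}
\langle|L(\tfrac12,\chi)|^6\rangle\sim\frac{42}{9!}E(3)\Big\langle\prod_{p|q}E_p(3)^{-1}\Big\rangle(\log Q)^9,
\end{equation*}
while \cite[Theorem 2]{BK}, which holds for each modulus, gives
\begin{equation*}
\langle|P_X(\chi)|^6\rangle\sim E(3)\Big\langle\prod_{p\leq X,\ p|q}E_p(3)^{-1}\Big\rangle(e^\gamma\log X)^9.
\end{equation*}
The two averages of products over primes are $\gg1$, and by \eqref{tail} they differ by $O(1/X)$. The second assertion now follows from the first.

\end{document}
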